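\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\mcl}{\mathcal}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\td}{\widetilde}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

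\begin{document}

\title[Spin glasses with a low-complexity covariance]{Free energy of spin glasses\\ with a low-complexity covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an arbitrary Gaussian field on $S^N$, where $S$ is a finite set. If the discrete gradients of its mean and covariance are bounded and have Gaussian width $o(N)$, then its free energy is given up to $o(N)$ by a variational formula of Parisi type, in which every site has its own order parameter. No convexity, symmetry between sites, independence of couplings or finite-dimensional overlap is assumed. In particular, the formula holds for arbitrary finite spins on every hypergraph of bounded rank with small codegrees.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main result}
For which disordered systems is Parisi's theory exact? The theory is normally developed for covariances that are functions of finitely many overlaps. For systems without disorder, there is a criterion for mean-field behavior that makes no reference to the form of the energy: its gradient should take few essentially different values \cite{CD,Eldan,Austin}. We prove that the same criterion, applied to the covariance, yields a Parisi formula.

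Fix a finite set $S$ with a marked element $0$, and an integer $N\ge1$. Let $(H(\si))_{\si\in S^N}$ be a centered Gaussian field, let $f:S^N\to\R$, and set
\begin{equation}\label{e.Z}
\xi(\si,\tau):=\E[H(\si)H(\tau)],\qquad Z:=\sum_{\si\in S^N}\exp\Big(H(\si)-\frac12\xi(\si,\si)+f(\si)\Big).
\end{equation}
We regard $\xi$ as a function on $(S^2)^N$, and mark the element $(0,0)$ of $S^2$. Let $B$ be $S$ or $S^2$, and let $g:B^N\to\R$. The \emph{gradient} of $g$ at $x\in B^N$ and the \emph{width} of $g$ are
\begin{equation}\label{e.grad}
\nabla g(x):=\big(g(x^{i,a})-g(x^{i,0})\big)_{i\le N,\,a\in B},\qquad w(g):=\E\max_{x}|\nabla g(x)\cdot W|.
\end{equation}
Here $x^{i,a}$ is obtained from $x$ by setting its $i$-th letter to $a$, and $W$ always denotes a standard Gaussian vector of the relevant dimension. We assume that, for some $L\ge1$,
\begin{equation}\label{e.ass}
\text{all entries of $\nabla f$ and $\nabla\xi$ lie in $[-L,L]$},\qquad \max_\si\xi(\si,\si)\le LN.
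\end{equation}
The small parameter is
\[
\de:=\frac{1+w(f)+w(\xi)}N .
\]
Let $\mcl P(B)\subset\R^B$ be the set of probability measures on $B$. We identify letters with Dirac masses. For $x=(x_i)\in\mcl P(B)^N$, we write $g(x)$ for the integral of $g$ against $x_1\otimes\cdots\otimes x_N$.

The formula is built from a function of a single site. Symmetric matrices are ordered by positive semidefiniteness, and $\cdot$ denotes the entrywise scalar product. Let $\Q_K$ be the set of sequences $0\le q_0\le\cdots\le q_{K-1}$ of symmetric matrices indexed by $S$. We view such a sequence as the path on $[0,1)$ equal to $q_k$ on $[k/K,(k+1)/K)$. We set $\Q:=\bigcup_K\Q_K$ and $\la q,p\ra:=\int_0^1q(u)\cdot p(u)\,\d u$.

Given $q\in\Q_K$ and $h\in\R^S$, let $y_0,\dots,y_{K-1}$ be independent centered Gaussian vectors in $\R^S$ with covariances $q_k-q_{k-1}$, where $q_{-1}=0$. Define
\begin{equation}\label{e.rec}
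\Phi_{K-1}:=\log\sum_{a\in S}\exp\Big(\sum_{k=0}^{K-1}y_k(a)-\frac{q_{K-1}(a,a)}2+h(a)\Big),\qquad
\Phi_{k-1}:=\frac Kk\log\E_{y_k}e^{\frac kK\Phi_k},
\end{equation}
and $\psi(q,h):=\E\Phi_0$. Refining the grid does not change this number. Up to sign and scaling, $\psi$ is the cascade transform of \cite{Mourrat}. For $\nu\in\mcl P(S)$, let $\Q(\nu)$ be the set of $p\in\Q$ such that every matrix $p(u)$ is a probability measure on $S^2$ with both marginals equal to $\nu$. We set
\begin{equation}\label{e.phiS}
\varphi(\nu,q):=\inf_{h\in\R^S}\{\psi(q,h)-h\cdot\nu\},\qquad
\mcl S(\nu,p):=\sup_{q\in\Q}\Big\{\varphi(\nu,q)+\frac12\la q,p\ra\Big\}.
\end{equation}
Finally, for $\nu=(\nu_i)\in\mcl P(S)^N$, let
\begin{equation}\label{e.HH}
\HH(\nu):=\inf_{p_1\in\Q(\nu_1),\dots,p_N\in\Q(\nu_N)}\Big\{\sum_{i=1}^N\mcl S(\nu_i,p_i)-\frac12\int_0^1\xi\big(p_1(u),\dots,p_N(u)\big)\,\d u\Big\}.
\end{equation}

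\begin{theorem}\label{t.main}
There is an absolute constant $c>0$, and a constant $C<\infty$ depending only on $|S|$ and $L$, such that under \eqref{e.ass},
\begin{equation}\label{e.main}
\Big|\E\log Z-\sup_{\nu\in\mcl P(S)^N}\{f(\nu)+\HH(\nu)\}\Big|\le CN\de^c .
\end{equation}
If the disorder average of the Gibbs measure is a product measure $\nu$, then \eqref{e.main} also holds with the supremum replaced by the value at this $\nu$.
\end{theorem}

One should think of $\nu_i$ as the law of the $i$-th spin, and of $p_i(u)$ as its joint law in two replicas that separate at height $u$ of an ultrametric tree. The function $\si\mapsto\xi(\si,\si)$ has a bounded gradient and width at most $w(\xi)$. It can therefore be added to $f$, and the normalization in \eqref{e.Z} is no restriction.

The quantity $\mcl S(\nu,p)$ is at least the Shannon entropy $\varphi(\nu,0)$ of $\nu$. Equality holds for the constant path $p=\nu\otimes\nu$, by \eqref{e.der} and Proposition~\ref{p.concave} below. For $\xi=0$, Theorem~\ref{t.main} is thus the naive mean-field approximation of \cite{CD,Eldan,Austin}, with a worse exponent. The vector spin glasses of \cite{Mourrat}, with independent spins taking finitely many values, have $\de=O(N^{-1/2})$. The next corollary describes a class with no exchangeability and no finite-dimensional overlap.

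\begin{corollary}\label{c.hyper}
Fix $r\ge2$, and let $\kappa\in[1/N,1]$. Let $(\Delta_e)$ be nonnegative weights on the nonempty subsets $e$ of $\{1,\dots,N\}$ of size at most $r$, such that
\begin{equation}\label{e.deg}
\sum_{e\ni i}\Delta_e\le L\quad\text{and}\quad\sum_{e\supset\{i,j\}}\Delta_e\le\kappa\qquad\text{for all }i\ne j .
\end{equation}

(1) Let $H=\sum_eH_e$ and $f=\sum_ef_e$. Assume that $H_e$ and $f_e$ depend only on the spins in $e$, that the $H_e$ are independent centered Gaussian fields, and that $\Var H_e(\si)$ and $|f_e(\si)|$ are at most $\Delta_e$. Then the left side of \eqref{e.main} is at most $CN\kappa^{c}$, with $C$ and $c>0$ now also depending on $r$.

(2) Suppose that only sets of size $r$ have positive weight, and that $\sum_{e\ni i}\Delta_e=r$ for every $i$. Let $(J_e)$ be independent standard Gaussians. Then, with $C$ also depending on $\beta$,
\[
\Big|\frac1N\E\log\sum_{\si\in\{\pm1\}^N}\exp\Big(\beta\sum_e\sqrt{\Delta_e}\,J_e\prod_{i\in e}\si_i\Big)-\mathsf P_r(\beta)\Big|\le C\kappa^c,
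\]
where $\mathsf P_r(\beta)$ is the Parisi value of the pure $r$-spin model.
\end{corollary}

Part (1) covers Potts, Blume--Capel and discrete vector spin glasses on any graph of large degree, with arbitrary external fields and biased couplings. Part (2) covers interactions along arithmetic progressions or triangles, and the gauge glass on the plaquettes of a torus of large dimension.

The theorem gives no information on lattices of fixed dimension and range, for which $\de$ is of order one. We have not tried to optimize $c$. We also make no claim on whether the bound of \cite{Mourrat}, which involves no supremum over $\nu$, is sharp.

\subsection{Previous works}
The Parisi formula was proved in \cite{Guerra,Talagrand,Pbook}, and was extended to vector spins with a convex covariance in \cite{Pvec}. Without convexity, Mourrat \cite{Mbip,Mourrat} bounded the free energy on one side by the solution of a Hamilton--Jacobi equation, and Chen and Mourrat \cite{CM} showed that any limit is a critical value of a Parisi functional. The limit has since been identified for multi-species models with centered Ising spins \cite{CIM}, spherical spins \cite{CMsph}, and Ising spins in a field \cite{BM}. For general i.i.d.\ vector spins, Ho \cite{Ho} proved that the limit exists, and Chen, Ho and Issa \cite{CHI} computed it.

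The last of these results is the closest to ours, and we claim no novelty for the models it covers. All these works deal with a bounded number of overlaps and with sites that are exchangeable within finitely many species. In \cite{CHI}, for instance, one fixes the empirical measure of the spins, so that permutations act transitively on configurations. Models with spatial structure have been studied in the Kac limit \cite{FT} and, for the Edwards--Anderson model, in the limit of large dimension \cite{EA1,EA2}. We know of no earlier formula for a general covariance.

Low-complexity gradients were introduced by Chatterjee and Dembo \cite{CD}. The formulation by Gaussian width is due to Eldan \cite{Eldan}, and general alphabets are treated in \cite{Austin}; see also \cite{BaM}.

We borrow several ideas. The enriched free energy, the monotonicity of $\nabla\xi$ along increasing paths, and the strategy of proving a supersolution property come from \cite{Mourrat}. Hopf-type formulas and constraints on the distribution of the spins come from \cite{CIM,BM,CHI}. The log-concavity of the disorder given a Gibbs sample was used by Aronow and Lopatto \cite{AL}, and for enriched models by Ho \cite{Ho}. The concavity in Proposition~\ref{p.concave} goes back to \cite{CIM} for a single Ising spin. It is stated for a constrained vector spin in a version of \cite{CHI}, and for the variances of an Ising model in \cite{EA2}. We give a direct proof of the form we need.

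Two steps are new. The first is a synchronization estimate that holds simultaneously for all overlaps in a family of small width (Proposition~\ref{p.sync}). Such a family may have $e^{o(N)}$ essentially different members, so it is out of reach of variance bounds and of the Ghirlanda--Guerra identities. The second is an interpolation whose direction depends on the configuration (Lemma~\ref{l.step}). It takes the place of viscosity solutions and works in any dimension.

\subsection{Organization of the paper}
Section~\ref{s.low} collects facts on sets of small width. Section~\ref{s.enriched} introduces the enriched free energy, and Section~\ref{s.concave} proves its concavity when the law of the configuration is prescribed. Section~\ref{s.sync} contains the synchronization estimate. The two inequalities in Theorem~\ref{t.main} are proved in Sections~\ref{s.upper} and~\ref{s.lower}. In Section~\ref{s.examples}, we estimate widths in examples and prove Corollary~\ref{c.hyper}.

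\section{Sets of low complexity}\label{s.low}

Until the end of Section~\ref{s.lower}, the letter $C$ denotes constants depending only on $|S|$ and $L$. We fix $\ep>0$ such that $1/\ep\ge2$ is an integer. A quantity is \emph{negligible} if it is at most $C\ep^{-b}\de^{1/b}N$ for some absolute constant $b\ge1$. The symbol $\oo$ stands for a negligible quantity that may change from line to line. Since $1/N\le\de\le C$, the quantities $1$, $\oo+\oo$, $\oo/\ep$ and $\sqrt{N\oo}$ are all negligible. It suffices to prove Theorem~\ref{t.main} with an error of $C\ep N+\oo$, since we can then take $\ep$ comparable to $\de^{1/(b^2+b)}$.

We write $|\cdot|$ and $|\cdot|_1$ for the Euclidean and $\ell^1$ norms. For a bounded set $\mcl V\subset\R^n$, let $w(\mcl V):=\E\sup_{v\in\mcl V}|v\cdot W|$. This is unchanged by passing to the convex hull, and a linear map increases it by at most a factor of its operator norm. For a finite set, $w(\mcl V)\le\max_v|v|\sqrt{2\log(2|\mcl V|)}$. A \emph{net} of $\mcl V$ is a subset that comes within $\ell^1$ distance $\ep N$ of every point of $\mcl V$. By Sudakov's inequality \cite{LT}, there is a net $\mcl N$ with
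\begin{equation}\label{e.sud}
\log|\mcl N|\le Cn\,w(\mcl V)^2/(\ep N)^2 .
\end{equation}
All nets below are chosen to satisfy this bound.

The definition of $\nabla g(x)$ in \eqref{e.grad} makes sense for $x\in\mcl P(B)^N$, and gives an average of gradients at points of $B^N$. Since $g$ is affine in each $x_i$,
\begin{equation}\label{e.chord}
g(x)-g(y)=\Big(\int_0^1\nabla g(y+\theta(x-y))\,\d\theta\Big)\cdot(x-y).
\end{equation}
Let $\mcl V_\xi\subset\R^{N\times S^2}$ be the convex hull of the gradients of $\xi$, and set
\[
\|x\|_\xi:=\sup_{v\in\mcl V_\xi}|v\cdot x| .
\]
Then $|\xi(x)-\xi(y)|\le\|x-y\|_\xi$ for $x,y\in\mcl P(S^2)^N$. For $x,y\in\R^{N\times S}$, we write $x\otimes y:=(x_{i,a}y_{i,b})_{i,a,b}$, so that $\xi(\si,\tau)=\xi(\si\otimes\tau)$.

The next lemma is a variant of weak regularity \cite{FK,TTV} in which the tests may depend on the approximant.

\begin{lemma}[Weak regularity]\label{l.reg}
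Let $\mcl D\subset[0,1]^n$ be compact and convex, and let $t>0$. For each $y\in\mcl D$, let $\mcl T(y)\subset[-R,R]^n$ have at most $M$ elements. There is a set $\mcl N\subset\mcl D$ with $\log|\mcl N|\le(Rn/t)^2\log(M+1)$ such that, for every $x\in\mcl D$, some $y\in\mcl N$ satisfies $v\cdot(x-y)\le t$ for all $v\in\mcl T(y)$.
\end{lemma}
\begin{proof}
Start from a fixed $y\in\mcl D$. As long as some $v\in\mcl T(y)$ violates the inequality, replace $y$ by the projection of $y+tv/(R^2n)$ onto $\mcl D$. This lowers $|x-y|^2$ by at least $t^2/(R^2n)$, so there are at most $(Rn/t)^2$ steps. Let $\mcl N$ be the set of all points that can be reached in this many steps.
\end{proof}

\begin{lemma}[Comparison with a Gaussian]\label{l.gauss}
Let $X$ have density proportional to $\exp(U(x)-|x|^2/2)$ on $\R^n$, with $U$ smooth and Lipschitz. Let $\|\cdot\|$ be a seminorm with $\|x\|\le\rho|x|$.

(1) For every $x\in\R^n$, we have $\E\|X-x\|\le\E\|W\|+\rho\,(\E|\nabla U(X)-x|^2)^{1/2}$.

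(2) If $U$ is concave, then $\E\|X-\E X\|\le\E\|W\|$, and the covariance of $X$ is at most the identity.
\end{lemma}
\begin{proof}
By the Gaussian transport and logarithmic Sobolev inequalities \cite{Ledoux}, the squared $2$-Wasserstein distance between $X$ and $x+W$ is at most their relative Fisher information $\E|\nabla U(X)-x|^2$. This gives (1). Part (2) follows from Harg\'e's theorem \cite{Harge}, which states that if $U$ is concave, then $\E g(X-\E X)\le\E g(W)$ for every convex $g$.
\end{proof}

\section{Enriched free energy}\label{s.enriched}

Fix $K\ge1$. A \emph{model} consists of a finite set $A$, a function $h:A\to\R$, and vectors $\lambda(\si)=(\lambda_0(\si),\dots,\lambda_K(\si))$, $\si\in A$, in a product of Euclidean spaces. Let $\gamma=\gamma_0\otimes\cdots\otimes\gamma_K$ be the standard Gaussian measure on this product, with variable $\omega=(\omega_0,\dots,\omega_K)$. Set
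\begin{gather*}
\mcl H(\si):=\lambda(\si)\cdot\omega-\frac12|\lambda(\si)|^2+h(\si),\\
\Phi_K:=\log\sum_{\si\in A}e^{\mcl H(\si)},\qquad\Phi_{k-1}:=\frac Kk\log\int e^{\frac kK\Phi_k}\,\d\gamma_k(\omega_k).
\end{gather*}
The \emph{free energy} of the model is $F[\mcl H]:=\int\Phi_0\,\d\gamma_0$. The vector $\lambda_K$ disappears after the first integration. Hence $F[\mcl H]$ depends only on $h$ and on the kernels
\[
\Gamma_k(\si,\tau):=\sum_{j=0}^k\lambda_j(\si)\cdot\lambda_j(\tau),\qquad0\le k\le K-1 .
\]
It equals $\psi_A(\Gamma,h)$, where $\psi_A$ and $\varphi_A$ denote the functions of \eqref{e.rec}--\eqref{e.phiS} with $S$ replaced by $A$.

By H\"older's inequality, each $\Phi_k$ is convex in $(\omega,h)$. It is smooth, and Lipschitz in $\omega$ with constant $\max_\si|\lambda(\si)|$.

Let $\G_k$ be generated by $\omega_0,\dots,\omega_k$. We define a law for $(\omega,\si)$, with expectation $\EE$, in three stages. First, $\omega_0$ has law $\gamma_0$. Next, given $\G_{k-1}$, the variable $\omega_k$ has density $\exp(\frac kK(\Phi_k-\Phi_{k-1}))$ with respect to $\gamma_k$. Last, given $\omega$, the configuration $\si$ has law $e^{\mcl H(\si)-\Phi_K}$. A summation by parts shows that the joint density is
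\begin{equation}\label{e.density}
\exp\big(\mcl H(\si)-V(\omega)\big)\,\d\gamma(\omega),\qquad V:=\frac1K\sum_{k=0}^{K-1}\Phi_k .
\end{equation}
Let $\tau^k$ have the same law as $\si$ given $\G_k$, and be conditionally independent of everything else given $\G_k$.

If $\mcl H$ is perturbed in a direction $u(\si,\omega)$, the derivative of $\Phi_k$ is $\EE[u\mid\G_k]$, by downward induction on $k$. In particular,
\begin{equation}\label{e.gradPhi}
\nabla_{\omega_j}\Phi_k=\EE[\lambda_j(\si)\mid\G_k]\qquad(j\le k).
\end{equation}
Likewise, $\nabla_h\Phi_k$ is the law of $\si$ given $\G_k$. It follows that the law of $(\si,\tau^k)$ depends only on $(\Gamma,h)$ for $k<K$, and that $\nabla_h\psi_A$ is the law of $\si$. We also have $\psi_A(\Gamma,h)\ge\max h-\max|\lambda|^2/2$. Consequently, if $\nu$ has full support, the infimum defining $\varphi_A(\nu,\Gamma)$ is attained, precisely at those $h$ for which $\si$ has law $\nu$.

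\begin{proposition}[Basic identities and inequalities]\label{p.basic}
(1) For $0\le j\le K$,
\begin{equation}\label{e.ibp}
\EE[\omega_j\mid\si]=\lambda_j(\si)-\frac1K\sum_{k=j}^{K-1}\EE[\lambda_j(\tau^k)\mid\si].
\end{equation}

(2) For two paths $\Gamma,\Gamma'$ and $\theta\in[0,1]$,
\begin{equation}\label{e.der}
\frac{\d}{\d\theta}\psi_A\big((1-\theta)\Gamma+\theta\Gamma',h\big)=-\frac1{2K}\sum_{k=0}^{K-1}\EE\big[(\Gamma'_k-\Gamma_k)(\si,\tau^k)\big],
\end{equation}
where $\EE$ refers to the interpolated model. In particular, if $\Gamma_k\le\Gamma'_k$ for all $k$, then $\psi_A(\Gamma',h)\le\psi_A(\Gamma,h)$.

(3) Let $\mcl H,\mcl H'$ be two models with the same $A$ and $\omega$, and let $\EE$ refer to $\mcl H$. Then $F[\mcl H']\ge F[\mcl H]+\EE[\mcl H'(\si)-\mcl H(\si)]$.

(4) Suppose that $e^{\mcl H'}\le\sum_{l=1}^Me^{\mcl H^l}$ pointwise, and that $|\lambda_0|^2\le CN$ in each model $\mcl H^l$. Then
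\[
F[\mcl H']\le\max_lF[\mcl H^l]+K\log M+C\sqrt{N\log M}.
\]
\end{proposition}
\begin{proof}
For (1), the gradient in $\omega$ of the logarithm of the Lebesgue density in \eqref{e.density} has mean zero given $\si$. We combine this with \eqref{e.gradPhi}.

For (2), realize the interpolated model with the vectors $\lambda^\theta_j=(\sqrt{1-\theta}\lambda_j,\sqrt\theta\lambda'_j)$. For $0<\theta<1$, the derivative is $\EE[\partial_\theta\lambda^\theta(\si)\cdot(\omega-\lambda^\theta(\si))]$. By \eqref{e.ibp}, this is the right side of \eqref{e.der}, which is continuous up to the endpoints. A positive semidefinite kernel has nonnegative mean at a conditionally i.i.d.\ pair, which gives the monotonicity.

For (3), Jensen's inequality and downward induction give $\Phi'_k-\Phi_k\ge\EE[\mcl H'(\si)-\mcl H(\si)\mid\G_k]$.

For (4), recall that $\zeta^{-1}\log\sum_le^{\zeta x_l}$ decreases in $\zeta>0$. Downward induction then gives $\Phi'_{k-1}\le\frac Kk\log\sum_l\exp(\frac kK\Phi^l_{k-1})$. Thus $\Phi'_0\le\max_l\Phi_0^l+K\log M$, and we conclude by Gaussian concentration.
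\end{proof}

We need two facts about a single site.

\begin{lemma}\label{l.site}
(1) Let $q\in\Q$, and let $\bar q\in\Q_K$ be obtained by averaging $q$ over the intervals $[k/K,(k+1)/K)$. Then $\varphi(\nu,q)\le\varphi(\nu,\bar q)$.

(2) If the entries of $q\in\Q$ are bounded by $3L$, then for each $\nu\in\mcl P(S)$ there is $h(\nu,q)\in[-1/\ep,0]^S$ such that $\psi(q,h(\nu,q))-h(\nu,q)\cdot\nu\le\varphi(\nu,q)+C\ep$.
\end{lemma}
\begin{proof}
(1) Work on a common grid. By \eqref{e.der}, the derivative of $\psi(\cdot,h)$ along the segment from $\bar q$ to $q$ is $-\frac12\la q-\bar q,p\ra$, where $p_k$ is the law of $(\si,\tau^k)$. This is the second moment matrix of the martingale $\EE[\si\mid\G_k]$, so $p$ is increasing. On each averaging interval $I$,
\[
\int_I(q-\bar q)\cdot p=\frac1{2|I|}\int_I\int_I(q(u)-q(u'))\cdot(p(u)-p(u'))\,\d u\,\d u'\ge0 .
\]

(2) Take $\lambda_K=0$, and let $h$ satisfy $\max h=0$. By \eqref{e.density}, the probability that $\si=a$ is $e^{h(a)}\int e^{-V(\omega+\lambda(a))}\,\d\gamma$. Since $V$ is $C$-Lipschitz and $|\lambda|\le C$, these integrals are comparable for different letters. Comparison with a letter at which $h=0$ gives $\partial_{h(a)}\psi\le Ce^{h(a)}$. Now choose such an $h$ within $\ep$ of the infimum, and raise to $-1/\ep$ all coordinates that lie below this value. The term $-h\cdot\nu$ does not increase, and $\psi$ increases by at most $Ce^{-1/\ep}$.
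\end{proof}

\section{Concavity}\label{s.concave}

\begin{proposition}[Concavity at a prescribed law]\label{p.concave}
For every finite set $A$ and every probability measure $\nu$ on $A$ with full support, the map $\Gamma\mapsto\varphi_A(\nu,\Gamma)$ is concave.
\end{proposition}

We first treat a single level, allowing for an additional log-concave disorder. The argument adapts the $L^2$ proof of the Brascamp--Lieb inequality \cite{BL}. Let $\Lambda(x):=\log\sum_{a\in A}e^{x_a}$.

\begin{lemma}\label{l.concave}
Let $X_0$ be a random vector in $\R^A$ with a log-concave law, independent of $W$, and let $\nu$ have full support. Then
\[
\Gamma\mapsto\inf_{h\in\R^A}\big\{\E\Lambda(X_0+\Gamma^{1/2}W+h)-h\cdot\nu\big\}
\]
is concave on the positive semidefinite matrices.
\end{lemma}
\begin{proof}
The proof has three steps.

\emph{Step 1.} The function is continuous, so we may assume that $\Gamma$ is positive definite. Then $X:=X_0+\Gamma^{1/2}W$ has a smooth, positive, log-concave density $\rho$. Let $h$ be a minimizer, and let $D$ be a symmetric matrix. It is enough to find $k\in\R^A$ such that
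\[
s\mapsto\E\Lambda\big(X_0+(\Gamma+sD)^{1/2}W+h+sk\big)-(h+sk)\cdot\nu
\]
has a nonpositive second derivative at $0$. Indeed, this function lies above the infimum and touches it at $s=0$.

Let $\pi:=\nabla\Lambda(x+h)$, and write $\la\cdot\ra$ for the average over $a$ with law $\pi$. Let $(e_a)$ be the canonical basis, $\chi_a:=e_a-\pi$, and $Q:=\nabla^2\Lambda(x+h)=\la\chi\chi^*\ra$. The derivatives of $\Lambda$ are the cumulants of $e_a$. By the heat equation, the second derivative in question is
\[
\E\Big[\Big(\frac12D\cdot\nabla^2+k\cdot\nabla\Big)^2\Lambda(X+h)\Big]=\E\Big[\Var_\pi\Big(k\cdot\chi+\frac12\chi\cdot D\chi\Big)-\frac12\tr\big((DQ)^2\big)\Big].
\]
Up to a term independent of $a$, the argument of the variance is $k_a+D_{aa}/2-(D\pi)_a$. After shifting $k$, we must therefore find $k$ such that
\begin{equation}\label{e.goal}
\E\Var_\pi(D\pi-k)\le\frac12\E\tr\big((DQ)^2\big).
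\end{equation}

\emph{Step 2.} We work in $L^2(A\times\R^A)$ with the density $\rho_a:=\pi_a\rho$, and denote its scalar product by $(\cdot,\cdot)$. For $u=(u_a(x))$, set
\[
(\T u)_a:=\nabla u_a-\la\nabla u\ra,\qquad(\mcl Lu)_a:=-\rho_a^{-1}\operatorname{div}\big(\rho_a(\T u)_a\big).
\]
Let $v:=D\pi-\la D\pi\ra$. We claim that for all smooth compactly supported $u$,
\begin{equation}\label{e.dual}
(v,\mcl Lu)^2\le\frac12\E\tr\big((DQ)^2\big)\,(\mcl Lu,\mcl Lu).
\end{equation}
Write $Y:=\T u$, and let $JY_a$ be the Jacobian matrix of $Y_a$. Two integrations by parts, and the inequality $-\nabla^2\log\rho_a\ge Q$, give
\[
(\mcl Lu,\mcl Lu)\ge\E\big\la\tr\big((JY)^2\big)+Y\cdot QY\big\ra .
\]
Since $\nabla\pi_a=\pi_a\chi_a$, we have $JY_a=\nabla^2u_a-\la\nabla^2u\ra-M$, where $M:=\la Y\chi^*\ra$. The matrix $\nabla^2u_a-\la\nabla^2u\ra$ is symmetric and centered. Hence $\la\tr((JY)^2)\ra\ge\tr(M^2)$.

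Let $\td M:=Q^{1/2}MQ^{-1/2}$. The inverse is taken on the range of $Q$, which contains every $\chi_a$. Then $\tr(\td M^2)=\tr(M^2)$, and $\la Y\cdot QY\ra\ge|\td M|^2$ by Bessel's inequality. With $\td M_{\rm s}$ the symmetric part of $\td M$, we obtain
\[
(\mcl Lu,\mcl Lu)\ge\E\big[\tr(\td M^2)+|\td M|^2\big]=2\,\E|\td M_{\rm s}|^2 .
\]
On the other hand, $\T v=QD\chi$, so
\[
(v,\mcl Lu)=\E\la Y\cdot QD\chi\ra=\E\big[(Q^{1/2}DQ^{1/2})\cdot\td M_{\rm s}\big].
\]
The Cauchy--Schwarz inequality now gives \eqref{e.dual}.

\emph{Step 3.} Write $v=v'+v''$, where $v'$ is the projection of $v$ onto the closure of the functions $\mcl Lu$ above. By \eqref{e.dual}, $(v',v')$ is at most the right side of \eqref{e.goal}. Since $\la\mcl Lu\ra=0$, we have $\la v''\ra=0$, and hence $(\T v'')_a=\nabla v''_a+\sum_bv''_b\nabla\pi_b$.

Orthogonality means that $\operatorname{div}(\rho_a(\T v'')_a)=0$ in the sense of distributions. This expresses $\Delta v''_a$ as a first-order operator with smooth coefficients applied to $v''$. Thus $v''$ is smooth. Let $\theta(x)$ be a smooth cutoff. Testing the equation against $\theta^2v''$ gives
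\[
\E\la\theta^2|\T v''|^2\ra\le4\,\E\la|\nabla\theta|^2(v'')^2\ra .
\]
Letting $\theta$ increase to $1$, we find that $\T v''=0$. The differences $v''_a-v''_b$ are therefore constant, so $v''=k-\la k\ra$ for some $k\in\R^A$. For this $k$, the left side of \eqref{e.goal} equals $(v',v')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.concave}]
We may assume that $K\ge2$. Consider the tree of depth $K-1$ with infinite degree. For $1\le k\le K-1$, attach to the children of each vertex of depth $k-1$ the points of an independent Poisson process with intensity $\zeta e^{-\zeta x}\,\d x$, where $\zeta=k/K$. Let $x_\alpha$ be the sum of the points along the path to the leaf $\alpha$. Let $G$ be an independent centered Gaussian field with covariance $\Gamma_{\alpha\wedge\alpha'}(\si,\tau)$, where $\alpha\wedge\alpha'$ is the depth of the last common ancestor. The basic identity for Poisson--Dirichlet cascades \cite[Section~2.3]{Pbook} reads
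\[
\E\log\sum_{\alpha,\si}e^{x_\alpha+G(\si,\alpha)-\frac12\Gamma_{K-1}(\si,\si)+h(\si)}=\psi_A(\Gamma,h)+\E\log\sum_\alpha e^{x_\alpha},
\]
and the last term is a finite constant.

At every vertex, keep only the $M$ largest points, and label them in a uniformly random order. Their joint density is proportional to
\[
\exp\Big(-\zeta\sum_{i=1}^Mx_i-\max_{i\le M}e^{-\zeta x_i}\Big),
\]
which is exchangeable and log-concave. Let $\psi^M(\Gamma,h)$ be the truncated version of the left side of the identity.

Apply Lemma~\ref{l.concave} on $A\times\{1,\dots,M\}^{K-1}$, with the product of $\nu$ and the uniform measure. By convexity in $h$ and invariance under tree automorphisms, the infimum can be restricted to functions of $\si$ alone. Absorbing $\frac12\Gamma_{K-1}(\si,\si)$ into $h$ changes it by a linear function of $\Gamma$. Hence $\inf_h\{\psi^M(\Gamma,h)-h\cdot\nu\}$ is concave in $\Gamma$.

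As $M\to\infty$, the function $\psi^M$ increases to $\psi_A$ plus a constant. The functions $\psi^M(\Gamma,h)-h\cdot\nu$ are uniformly Lipschitz in $h$, and uniformly coercive modulo constants. The infima therefore converge.
\end{proof}

\section{Synchronization}\label{s.sync}

From now on, we take
\[
K:=\ep^{-4},\qquad\eta:=\ep^5,
\]
and $A\subset S^N\subset\R^{N\times S}$. A model is \emph{regularized} if each of $\omega_0,\dots,\omega_K$ contains a block $z_j\in\R^{N\times S}$ whose coefficient in $\lambda_j(\si)$ is $\sqrt\eta\,\si$. These blocks add $(k+1)\eta\,\si\cdot\tau$ to $\Gamma_k$. By \eqref{e.der}, they lower the free energy by an amount in $[0,\ep N]$. We set
\[
m_k:=\EE[\si\mid\G_k],\qquad\bar m_k(\si):=\EE[m_k\mid\si]=\EE[\tau^k\mid\si].
\]
A possibly random seminorm on $\R^{N\times S}$ is \emph{admissible} if $\|x\|\le C\sqrt N|x|$ and $\E_W\|W\|\le\oo$, with deterministic bounds.

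\begin{proposition}[Uniform synchronization]\label{p.sync}
In every regularized model, the following hold.

(1) If $\|\cdot\|_k$ is admissible and $\G_k$-measurable for each $k$, then
\begin{equation}\label{e.sync1}
\frac1K\sum_{k=0}^{K-1}\EE\|\si-m_k\|_k\le C\ep N+\oo .
\end{equation}

(2) We have
\begin{equation}\label{e.sync2}
\frac1K\sum_{k=0}^{K-1}\EE\big\|\si\otimes\tau^k-\si\otimes\bar m_k(\si)\big\|_\xi\le C\ep N+\oo .
\end{equation}

(3) For $k<K$ and $\si,\si'\in A$, we have $|\bar m_k(\si)-\bar m_k(\si')|\le2K\eta^{-1/2}|\lambda(\si)-\lambda(\si')|$.
\end{proposition}

The idea is to write $\si-m_k$ as a combination of standard Gaussian vectors, plus an error of small Euclidean norm. An admissible seminorm is small on both.

\begin{proof}
\emph{Step 1.} Let $d_j:=\EE|m_j-m_{j-1}|^2$, so that $\sum_jd_j\le|\si|^2=N$. For $1\le j\le K-1$, define
\[
\alpha_j:=\frac{z_j}{\sqrt\eta}-\frac jKm_{j-1},\qquad\beta_j:=\frac{z_j-z_{j+1}}{\sqrt\eta}+\frac{m_{j-1}}K,\qquad\text{and let}\qquad\beta_K:=\frac{z_K}{\sqrt\eta}-\si .
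\]
We show that
\begin{equation}\label{e.ab}
\EE\|\alpha_j\|\le C\sqrt{Nd_j}+\oo,\qquad\EE\|\beta_j\|\le\frac CK\sqrt{Nd_j}+\oo,\qquad\EE\|\beta_K\|\le\oo .
\end{equation}
In the bound on $\alpha_j$, the seminorm is admissible and $\G_{j-1}$-measurable. In the bound on $\beta_j$, for $j\le K$, it may in addition depend on $\si$.

For $\alpha_j$, condition on $\G_{j-1}$ and on the coordinates of $\omega_j$ other than $z_j$. The law of $z_j$ is then as in Lemma~\ref{l.gauss}, with $\nabla U=\frac jK\sqrt\eta\,m_j$ by \eqref{e.gradPhi}. Apply part (1) of the lemma with $x=\frac jK\sqrt\eta\,m_{j-1}$.

For $\beta_j$ with $j<K$, condition on $\si$, on $z_j+z_{j+1}$, and on all blocks of $\omega$ other than $z_j$ and $z_{j+1}$. The remaining variable is $X=(z_j-z_{j+1})/\sqrt2$. In the exponent of \eqref{e.density}, only $\Phi_j$ depends on $X$. The law of $X$ is thus as in Lemma~\ref{l.gauss}, with $\nabla U=-K^{-1}\sqrt{\eta/2}\,m_j$. The vector $m_{j-1}$ is fixed by the conditioning, and we take $x=-K^{-1}\sqrt{\eta/2}\,m_{j-1}$.

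Finally, $V$ does not depend on $z_K$. Hence $z_K-\sqrt\eta\,\si$ is a standard Gaussian vector independent of $\si$ and $\G_{K-1}$. This proves \eqref{e.ab}.

\emph{Step 2.} We prove (1). Put $x_j:=m_{j-1}-\si$. For $1\le j\le K-1$, the variables $z_i$ cancel in
\[
r_j:=\sum_{i=j}^K\beta_i-\alpha_j=\frac jKx_j+\frac1K\sum_{i=j}^{K-1}x_i .
\]
With $s_j:=\sum_{i=j}^{K-1}x_i$ and $s_K=0$, this reads $\frac{s_j}j-\frac{s_{j+1}}{j+1}=\frac{Kr_j}{j(j+1)}$. Consequently,
\begin{equation}\label{e.invert}
x_j=\frac Kjr_j-K\sum_{i=j}^{K-1}\frac{r_i}{i(i+1)} .
\end{equation}
By the Cauchy--Schwarz inequality, $K^{-1}\sum_i\sqrt{Nd_i}\le\ep^2N$. For $i\ge j$, the bounds \eqref{e.ab} therefore give
\[
\EE\|r_i\|_{j-1}\le t_i:=C\sqrt{Nd_i}+C\ep^2N+\oo .
\]
Summing \eqref{e.invert} over $j$, and exchanging the order of summation, we find
\[
\frac1K\sum_{j=\ep K}^{K-1}\EE\|x_j\|_{j-1}\le\frac2{\ep K}\sum_{i=1}^{K-1}t_i\le C\ep N+\oo .
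\]
There are at most $\ep K$ other indices $j\in\{1,\dots,K\}$, and $\|x_j\|_{j-1}\le CN$ for each of them. This proves \eqref{e.sync1}.

\emph{Step 3.} We prove (2). For each $\si$, the seminorm $\|x\|_\si:=\|\si\otimes x\|_\xi$ is admissible, since it is associated with a coordinate projection of $\mcl V_\xi$. The $k$-th term of \eqref{e.sync2} is at most
\begin{equation}\label{e.split}
\EE\|\tau^k-m_k\|_\si+\EE\|m_k-\bar m_k(\si)\|_\si .
\end{equation}
By symmetry, the first term equals $\EE\|\si-m_k\|_{\tau^k}$. We can realize $\tau^k$ as a function of $(\omega_0,\dots,\omega_k)$ and of an independent uniform variable. Once this variable is fixed, \eqref{e.sync1} applies.

For the second term, let $k\le K-2$, and write
\[
m_k=K\beta_{k+1}-K\eta^{-1/2}(z_{k+1}-z_{k+2}).
\]
Subtract the conditional means given $\si$. Since $V$ is convex, the law of $\omega$ given $\si$ satisfies the assumption of Lemma~\ref{l.gauss}(2). The centered version of the last term thus contributes $\oo$. Hence the second term of \eqref{e.split} is at most
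\[
2K\,\EE\|\beta_{k+1}\|_\si+\oo\le C\sqrt{Nd_{k+1}}+\oo .
\]
We average over $k$, bounding the term $k=K-1$ by $CN$, and obtain \eqref{e.sync2}.

\emph{Step 4.} By \eqref{e.ibp}, we have $\bar m_k(\si)=-K\eta^{-1/2}\,\EE[z_k-z_{k+1}\mid\si]$. The law of $\omega$ given $\si$ is the tilt of $e^{-V}\d\gamma$ by the linear function $\lambda(\si)\cdot\omega$. By Lemma~\ref{l.gauss}(2), all linear tilts of this measure have covariance at most the identity. The mean is therefore a $1$-Lipschitz function of the tilt, which gives (3).
\end{proof}

\section{The upper bound}\label{s.upper}

For $v\in\R^{N\times S^2}$, define
\[
\td v_{i,a,b}:=v_{i,a,b}-v_{i,a,0}-v_{i,0,b}+v_{i,0,0},\qquad v^\circ_{i,a}:=v_{i,a,0}.
\]
For $q\in\Q_K^N$, we write $q_k\in\R^{N\times S^2}$ for the family of values at level $k$, and $\la q,p\ra:=\sum_i\la q_i,p_i\ra$. Let
\[
\mcl K:=\big\{q\in\Q_K^N\ :\ \text{for each $k$, there is $v\in\mcl V_\xi$ with }q_k=\td v\big\}.
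\]
This set is convex, its width is at most $CK\de N$, and its elements have entries bounded by $3L$. The following lemma plays the role of properness in \cite{Mourrat}.

\begin{lemma}\label{l.proper}
Let $p\in\Q_K^N$ be such that $p_k\in\mcl P(S^2)^N$ for every $k$, and let $v_k:=\nabla\xi(p_k)$. Then $v_k$ is symmetric at each site, and $(\td v_k)_k\in\mcl K$.
\end{lemma}
\begin{proof}
Let $M_{i,k}(a,b)$ be the value of $\xi$ at $p_k$ after its $i$-th component is replaced by the letter $(a,b)$. This matrix is symmetric. For $x\in\R^S$, the number $x\cdot M_{i,k}x$ is the scalar product of the positive semidefinite matrix $\xi$ with the tensor product of $xx^*$ and the matrices $p_{j,k}$, $j\ne i$. It is therefore nonnegative and increasing in $k$. The $(a,b)$ entry of $\td v_k$ at site $i$ is $(e_a-e_0)\cdot M_{i,k}(e_b-e_0)$, so $(\td v_k)_k$ is also positive semidefinite and increasing.
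\end{proof}

Fix a net $\mcl K_0$ of $\mcl K$. For $\nu\in\mcl P(S)^N$, let $\mcl T(\nu)\subset\R^{N\times S}$ consist of
\begin{itemize}
\item a net of the set of gradients of $f$;
\item a net of $\{\pm v^\circ:v\in\mcl V_\xi\}$;
\item the vectors $(-h(\nu_i,q_i))_{i\le N}$ for $q\in\mcl K_0$, with $h$ from Lemma~\ref{l.site}.
\end{itemize}
By \eqref{e.sud}, $\log|\mcl T(\nu)|\le\oo$ uniformly in $\nu$. All entries of these vectors are bounded by $R:=L/\ep$. We set
\[
A(\nu):=\{\si\in S^N\ :\ v\cdot(\si-\nu)\le\ep N\text{ for all }v\in\mcl T(\nu)\},
\]
and write $Z(A)$ for the sum in \eqref{e.Z} restricted to $A$. By the choice of the nets and \eqref{e.chord},
\begin{equation}\label{e.cell}
f(\si)\le f(\nu)+2\ep N,\qquad|v^\circ\cdot(\si-\nu)|\le2\ep N\qquad(\si\in A(\nu),\ v\in\mcl V_\xi).
\end{equation}

\begin{proposition}[Upper bound on a cell]\label{p.upper}
If $A(\nu)$ is nonempty, then
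\[
\E\log Z(A(\nu))\le f(\nu)+\HH(\nu)+C\ep N+\oo .
\]
\end{proposition}

Fix such a $\nu$, and paths $p_i\in\Q(\nu_i)$. Let $\bar p\in\Q_K^N$ be obtained by averaging them over the intervals of the grid.

For $t\in[0,1]$ and $q\in\Q_K^N$, let $F(t,q)$ be the free energy of the regularized model on $A(\nu)$ with $h=0$ and
\[
\Gamma_k(\si,\tau)=t\,\xi(\si,\tau)+q_k\cdot(\si\otimes\tau)+(k+1)\eta\,\si\cdot\tau .
\]
The three terms are carried by separate blocks of $\omega$. In particular, writing $\xi(\si,\tau)=\lambda^H(\si)\cdot\lambda^H(\tau)$, the variable $\omega_0$ contains a block $\omega^H$ with coefficient $\sqrt t\,\lambda^H(\si)$. The next lemma trades a small part of $H$ for external fields.

\begin{lemma}[One interpolation step]\label{l.step}
Let $s:=\ep^{10}$ and $t\in[s,1]$, and let $q\in\Q_K^N$ have entries bounded by $3L$. There exists $g\in\mcl K$ such that
\[
F(t,q)\le F(t-s,q+sg)+\frac s2\Big(\la g,\bar p\ra-\int_0^1\xi(\bar p)\Big)+CsN\Big(\ep+\frac st\Big)+\oo .
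\]
\end{lemma}
\begin{proof}
Throughout, $\mcl H$, $\lambda$ and $\EE$ refer to the model at $(t,q)$.

\emph{Step 1.} We construct a label $\ell=\ell(\si)$ with at most $e^{\oo}$ values, and for each value $l$ a path $p^l$ as in Lemma~\ref{l.proper}, such that
\begin{equation}\label{e.label}
\frac1K\sum_{k=0}^{K-1}\EE\|\si\otimes\tau^k-p_k^{\ell}\|_\xi\le C\ep N+\oo .
\end{equation}
Apply Lemma~\ref{l.reg} to the cube $[0,1]^{N\times S^2}$, with threshold $\ep N$ and a net of $\mcl V_\xi\cup-\mcl V_\xi$ as tests. It shows that the cube is covered by $e^{\oo}$ balls of radius $2\ep N$ for $\|\cdot\|_\xi$. Let $\ell(\si)$ record, for each $k<K$, a ball containing $\si\otimes\bar m_k(\si)$.

By \eqref{e.sync2}, the bound \eqref{e.label} holds with the centers of these balls in place of $p^\ell_k$. By Jensen's inequality, at the cost of a factor $2$, it also holds with $\EE[\si\otimes\tau^k\mid\ell]=\EE[\si\otimes m_k\mid\ell]$ in their place.

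To obtain an increasing path, let $m'_k:=\EE[\si\mid\G_k,\ell]$ and
\[
p_k^\ell:=\EE[\si\otimes m'_k\mid\ell]=\EE[m'_k\otimes m'_k\mid\ell].
\]
Given $\ell$, the sequence $(m'_k)$ is a martingale in $\mcl P(S)^N$. Thus $p^\ell$ is as in Lemma~\ref{l.proper}. Moreover,
\[
\EE\big\|p_k^\ell-\EE[\si\otimes m_k\mid\ell]\big\|_\xi\le L\,\EE|m'_k-m_k|_1 .
\]
On the event $\{\ell=l\}$, the vector of signs of $m'_k-m_k$ agrees with a $\G_k$-measurable vector $u_k^l\in[-1,1]^{N\times S}$. Hence
\[
\EE|m'_k-m_k|_1=\EE[u_k^\ell\cdot(\si-m_k)]\le\EE\max_l|u_k^l\cdot(\si-m_k)| .
\]
There are only $e^{\oo}$ labels, so the last maximum defines an admissible, $\G_k$-measurable seminorm. Now \eqref{e.sync1} gives \eqref{e.label}.

\emph{Step 2.} For each label $l$, set
\[
v_k^l:=\int_0^1\nabla\xi\big((1-\theta)\bar p_k+\theta p_k^l\big)\,\d\theta,\qquad g_k^l:=\td{v_k^l}.
\]
By Lemma~\ref{l.proper}, $g^l\in\mcl K$. By \eqref{e.chord}, $\xi(p_k^l)-\xi(\bar p_k)=v_k^l\cdot(p_k^l-\bar p_k)$. Since $\bar p_k$ has marginals $\nu$, it follows that
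\begin{multline*}
\xi(\si,\tau)-\xi(\bar p_k)-g_k^l\cdot(\si\otimes\tau-\bar p_k)\\
=\xi(\si,\tau)-\xi(p_k^l)-v_k^l\cdot(\si\otimes\tau-p_k^l)+(v_k^l)^\circ\cdot(\si+\tau-2\nu).
\end{multline*}
For $\si,\tau\in A(\nu)$, the right side is at least $-2\|\si\otimes\tau-p_k^l\|_\xi-4\ep N$, by \eqref{e.cell}. With \eqref{e.label}, we get
\begin{equation}\label{e.sign}
\frac1K\sum_{k=0}^{K-1}\EE\big[\xi(\si,\tau^k)-\xi(\bar p_k)-g_k^\ell\cdot(\si\otimes\tau^k-\bar p_k)\big]\ge-C\ep N-\oo .
\end{equation}

\emph{Step 3.} We now move each configuration in the direction given by its label. Let $\mu^l(\si)$ be the vector with components
\[
-\frac{\lambda^H(\si)}{2\sqrt t}\ \text{ on }\omega^H,\qquad\frac{(g_j^l-g_{j-1}^l)\si}{2\sqrt\eta}\ \text{ on }z_j\quad(0\le j\le K-1),
\]
and zero elsewhere. Here $g^l_{-1}=0$, and the matrices act site by site. We have
\begin{equation}\label{e.mu}
\sum_{j=0}^k\mu_j^l(\si)\cdot\lambda_j(\tau)=\frac12\big(g_k^l\cdot(\si\otimes\tau)-\xi(\si,\tau)\big),\qquad|\mu^l(\si)|^2\le CN\Big(\frac1t+\frac K\eta\Big).
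\end{equation}
Let $\mcl H^l$ be the model with vectors $\lambda+s\mu^l$ and with $h$ equal to the constant
\[
c_l:=\frac s2\Big(\la g^l,\bar p\ra-\int_0^1\xi(\bar p)\Big).
\]
Its kernels are those of the model at $(t-s,q+sg^l)$, plus the positive semidefinite kernels $s^2\sum_{j\le k}\mu_j^l(\si)\cdot\mu_j^l(\tau)$. By Proposition~\ref{p.basic}(2), $F[\mcl H^l]\le F(t-s,q+sg^l)+c_l$.

Define $\mcl H'(\si):=\mcl H^{\ell(\si)}(\si)$. Parts (3) and (4) of Proposition~\ref{p.basic} give
\[
F(t,q)+\EE[\mcl H'(\si)-\mcl H(\si)]\le F[\mcl H']\le\max_l\{F(t-s,q+sg^l)+c_l\}+\oo .
\]
It remains to bound from below the mean of
\[
\mcl H'(\si)-\mcl H(\si)=s\,\mu^\ell(\si)\cdot(\omega-\lambda(\si))+c_\ell-\frac{s^2}2|\mu^\ell(\si)|^2 .
\]
The label is a function of $\si$, so \eqref{e.ibp} applies. Together with \eqref{e.mu}, it shows that the mean of the first two terms is $s/2$ times the left side of \eqref{e.sign}. Since $sK/\eta=\ep$, the last term is at least $-CsN(\ep+s/t)$. This completes the proof.
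\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.upper}]
By \eqref{e.cell} and the bound on the cost of regularization,
\[
\E\log Z(A(\nu))\le f(\nu)+F(1,0)+3\ep N .
\]
Apply Lemma~\ref{l.step} successively at $t=1,1-s,\dots,s$. The final path $q$ is the average of the $1/s$ directions used, so it belongs to $\mcl K$. The sum of the terms $s^2/t$ is at most $s(1+\log(1/s))\le C\ep$, and $\oo/s$ is negligible. Hence
\[
F(1,0)\le F(0,q)+\frac12\la q,\bar p\ra-\frac12\int_0^1\xi(\bar p)+C\ep N+\oo .
\]
By \eqref{e.der}, we may replace $q$ by a nearby element of $\mcl K_0$ at a cost of $\ep N$.

Let $h=(h(\nu_i,q_i))_{i\le N}$. On $A(\nu)$, we have $h\cdot(\si-\nu)+\ep N\ge0$. The free energy $F(0,q)$ can only increase if we remove the regularization, add this quantity to the energy, and extend the sum to $S^N$. The resulting model factorizes over the sites. By Lemma~\ref{l.site}(2),
\[
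F(0,q)\le\sum_{i=1}^N\big(\psi(q_i,h_i)-h_i\cdot\nu_i\big)+\ep N\le\sum_{i=1}^N\varphi(\nu_i,q_i)+C\ep N .
\]
Since $q$ is constant on the intervals of the grid, $\la q,\bar p\ra=\la q,p\ra$. Each $p_i$ is increasing with trace at most $1$, so $\int_0^1|p_i-\bar p_i|_1\le C/K$. Thus $|\int_0^1\xi(p)-\int_0^1\xi(\bar p)|\le CN/K$. We conclude that
\[
F(1,0)\le\sum_{i=1}^N\mcl S(\nu_i,p_i)-\frac12\int_0^1\xi(p)+C\ep N+\oo .
\]
The errors do not depend on $p$, and we take the infimum over $p$.
\end{proof}

\section{The lower bound}\label{s.lower}

\begin{proposition}[Lower bound]\label{p.lower}
For every $\nu\in\mcl P(S)^N$,
\[
\E\log Z\ge f(\nu)+\HH(\nu)-C\ep N-\oo .
\]
\end{proposition}
\begin{proof}
We identify $\nu$ with the product measure, and let $A$ be its support. Consider the regularized model on $A$ with kernels $\Gamma_k(\si,\tau)=\xi(\si,\tau)+(k+1)\eta\,\si\cdot\tau$. Choose $h:A\to\R$ attaining the infimum in $\varphi_A(\nu,\Gamma)$. We know nothing about the form of $h$, but $\si$ has law $\nu$ under $\EE$. Set
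\[
p_k:=\EE[\si\otimes\tau^k]=\EE[m_k\otimes m_k].
\]
Since $(m_k)$ is a martingale with mean $\nu$, the path at site $i$ belongs to $\Q(\nu_i)\cap\Q_K$.

\emph{Step 1.} We show that
\begin{equation}\label{e.hj}
\frac1K\sum_{k=0}^{K-1}\big|\EE\,\xi(\si,\tau^k)-\xi(p_k)\big|\le C\ep N+\oo .
\end{equation}
By \eqref{e.sync2}, it suffices to prove that $\EE\|\si\otimes\bar m_k(\si)-p_k\|_\xi\le\ep N+\oo$ for each $k$. Note that $p_k$ is the mean of $\si\otimes\bar m_k(\si)$.

Let $d$ be the Hamming distance. By \eqref{e.ass}, $|\lambda(\si)-\lambda(\si')|^2\le Cd(\si,\si')$. For $v$ in a net $\mcl N$ of $\mcl V_\xi$, let $G_v(\si):=v\cdot(\si\otimes\bar m_k(\si))$. Proposition~\ref{p.sync}(3) gives
\[
|G_v(\si)-G_v(\si')|\le CK\eta^{-1/2}\sqrt{Nd(\si,\si')}.
\]
Under a product measure, the distance to a set of measure at least $1/2$ exceeds $t$ with probability at most $2e^{-t^2/(8N)}$, see \cite{Ledoux}. Apply this to the $2|\mcl N|$ sets on which a function $G_v$ is at least, or at most, its median. The expected maximum of these distances is at most $C\sqrt{N\log(4|\mcl N|)}\le\oo$. Hence $\EE\max_{v\in\mcl N}|G_v-\EE G_v|\le\oo$. Passing from $\mcl N$ to $\mcl V_\xi$ costs $\ep N$, and \eqref{e.hj} follows.

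\emph{Step 2.} Let $q\in\Q_K^N$, and let $\Gamma'_k(\si,\tau):=q_k\cdot(\si\otimes\tau)$. For this path, take the sum over $i$ of the minimizers of the single-site problems on the supports of the $\nu_i$. The resulting model factorizes over sites, so $\si$ has law $\nu$ in it. This sum is therefore a minimizer for $\varphi_A(\nu,\Gamma')$. Since the infimum in \eqref{e.phiS} allows $h$ to tend to $-\infty$ off the support of $\nu_i$, we get
\[
\sum_{i=1}^N\varphi(\nu_i,q_i)\le\varphi_A(\nu,\Gamma').
\]
Along the segment from $\Gamma$ to $\Gamma'$, the function $\varphi_A(\nu,\cdot)$ is concave, by Proposition~\ref{p.concave}. It lies below $\psi_A(\cdot,h)-h\cdot\nu$, and touches it at $\Gamma$. It therefore lies below the tangent of this function at $\Gamma$. By \eqref{e.der} and \eqref{e.hj},
\begin{align*}
\varphi_A(\nu,\Gamma')&\le\varphi_A(\nu,\Gamma)-\frac1{2K}\sum_{k=0}^{K-1}\EE[(\Gamma'_k-\Gamma_k)(\si,\tau^k)]\\
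&\le\varphi_A(\nu,\Gamma)-\frac12\la q,p\ra+\frac12\int_0^1\xi(p)+C\ep N+\oo .
\end{align*}
The error does not depend on $q$. Since $p$ is constant on the intervals of the grid, Lemma~\ref{l.site}(1) shows that the supremum defining $\mcl S(\nu_i,p_i)$ can be restricted to $\Q_K$. Taking the supremum over $q$, we obtain
\[
\HH(\nu)\le\varphi_A(\nu,\Gamma)+C\ep N+\oo .
\]
Finally, using $f$ as a competitor in the infimum, and then removing the regularization,
\[
\varphi_A(\nu,\Gamma)\le\psi_A(\Gamma,f)-f(\nu)\le\E\log Z-f(\nu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The lower bounds follow from Proposition~\ref{p.lower}. For the upper bound, apply Lemma~\ref{l.reg} to $\mcl P(S)^N$, with the tests $\mcl T(\nu)$ and threshold $\ep N$. It shows that $S^N$ is covered by $e^{\oo}$ nonempty sets of the form $A(\nu)$. Each $\log Z(A(\nu))$ is a $\sqrt{LN}$-Lipschitz function of a standard Gaussian vector. By Gaussian concentration, $\E\log Z$ exceeds the largest of their means by at most $\oo$. Proposition~\ref{p.upper} then gives \eqref{e.main}.

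Suppose now that the averaged Gibbs measure is a product measure $\nu$. By Hoeffding's inequality,
\[
\E\Big[1-\frac{Z(A(\nu))}Z\Big]\le|\mcl T(\nu)|\exp\Big(-\frac{\ep^2N}{2R^2}\Big).
\]
If the right side is at most $1/4$, then $Z\le2Z(A(\nu))$ with probability at least $1/2$. Both logarithms have variance at most $LN$, so $\E\log Z\le\E\log Z(A(\nu))+C\sqrt N$. Proposition~\ref{p.upper} then applies with this $\nu$.

If the right side exceeds $1/4$, then $N$ itself is negligible. In this case it suffices to observe that $\E\log Z\le f(\nu)+CN$ and $\HH(\nu)\ge-LN/2$.
\end{proof}

\section{Examples}\label{s.examples}

\subsection{Functions of generalized overlaps}
A sum of single-site functions has a constant gradient, hence width $O(\sqrt N)$ when this gradient is bounded. Small width is preserved by smooth operations.

\begin{proposition}[Closure under smooth functions]\label{p.closure}
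Let $g_1,\dots,g_r:B^N\to[-LN,LN]$ have gradients with entries in $[-L,L]$, and let $G\in C^2(\R^r)$. Then $g:=NG(g_1/N,\dots,g_r/N)$ has gradient entries bounded by $C$, and $w(g)\le C(1+\sum_jw(g_j))$. Here $C$ depends only on $G$, $r$, $L$ and $|B|$.
\end{proposition}
\begin{proof}
By Taylor's formula, each entry of $\nabla g(x)$ is within $C/N$ of the corresponding entry of $\sum_j\partial_jG(g_1(x)/N,\dots,g_r(x)/N)\,\nabla g_j(x)$.
\end{proof}

Taking for $g_j$ the entries of the overlap matrix, we find that the covariances of \cite{Mourrat}, when $C^2$, have width $O(\sqrt N)$ on any finite set of spin values. One can equally take for $g_j$ any covariances of small width, such as link overlaps of graphs of large degree. If $G$ is a polynomial with nonnegative coefficients, then $g$ is again a covariance by the Schur product theorem, and Theorem~\ref{t.main} applies to it.

\subsection{Hypergraphs}

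\begin{proposition}[Small codegrees imply small width]\label{p.hyper}
Assume \eqref{e.deg}, with sets of size at most $r$ and $\kappa\in[1/N,1]$. Let $g=\sum_eg_e$, where $g_e$ depends only on the letters in $e$ and $|g_e|\le\Delta_e$. Then the entries of $\nabla g$ are bounded by $2L$, and $w(g)\le CN\kappa^{1/(2r+3)}$, with $C$ depending only on $r$, $L$ and $|B|$.
\end{proposition}
\begin{proof}
The first claim is immediate. Fix $x\in B^N$, and let $\theta:=\kappa^{1/(r+1)}$. Let $I$ contain each site independently with probability $\theta$, and set
\[
\widehat v_{i,a}:=\sum_{e\ni i}\theta^{1-|e|}\,\mathbf 1_{\{e\setminus\{i\}\subset I\}}\,\nabla g_e(x)_{i,a}.
\]
This vector has mean $\nabla g(x)$, and is determined by $I$ and the restriction of $x$ to $I$. Two terms of the sum are independent unless their sets share a site other than $i$. Hence $\Var\widehat v_{i,a}\le4rL\theta^{-r}\kappa=4rL\theta$.

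By Markov's inequality, some $I$ satisfies both $|I|\le3\theta N$ and $|\widehat v-\nabla g(x)|^2\le C\theta N$. Clipping the entries of $\widehat v$ to $[-2L,2L]$ preserves the latter bound. As $x$ varies, at most $\exp(CN\theta\log(e/\theta))$ vectors $\widehat v$ arise. Therefore
\[
w(g)\le C\sqrt N+CN\sqrt{\theta\log(e/\theta)}\le CN\kappa^{1/(2r+3)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.hyper}]
For (1), apply Proposition~\ref{p.hyper} to $f$ and to $\xi=\sum_e\E[H_e(\si)H_e(\tau)]$, and then use Theorem~\ref{t.main}.

For (2), flipping one spin together with the couplings that contain it leaves the law of the model unchanged. The averaged Gibbs measure is thus uniform, and the second part of Theorem~\ref{t.main} applies with every $\nu_i$ equal to the uniform measure $\nu_0$ on $\{\pm1\}$.

For $p_i\in\Q(\nu_0)$, let $x_{p_i}(u):=\sum_{a,b}ab\,p_i(u)(a,b)$. This is nonnegative, because $p_i(u)$ is positive semidefinite. As for the balanced models of \cite{BS}, the inequality of arithmetic and geometric means gives
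\[
\xi(p(u))=\beta^2\sum_e\Delta_e\prod_{i\in e}x_{p_i}(u)\le\beta^2\sum_{i=1}^Nx_{p_i}(u)^r,
\]
with equality when all the $p_i$ coincide. It follows that
\[
\frac1N\HH(\nu)=\inf_{p\in\Q(\nu_0)}\Big\{\mcl S(\nu_0,p)-\frac{\beta^2}2\int_0^1x_p(u)^r\,\d u\Big\}.
\]
Neither this number nor $\xi(\si,\si)/N=\beta^2$ depends on $N$ or on the weights. Constant weights on all sets of size $r$ give the pure $r$-spin model, with $\kappa=O(1/N)$. Its limit free energy is $\mathsf P_r(\beta)$ by \cite{Guerra,Talagrand,Pbook}, which identifies the constant.
\end{proof}

\end{document}
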